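\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}_2}
\newcommand{\Pl}{\mathcal{M}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\title{Br\"ocker's $t$-invariant of real algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a real algebraic set of dimension $d$, and let $t(V)$ be the least
number such that every open semialgebraic subset of $V$ is a union of $t(V)$
basic open sets. L.~Br\"ocker bounded $t(V)$ by a doubly exponential function
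of $d$, whose value at $d=3$ is $1719$. We show that $t(V)=6$ for $d=3$, and
that $t(V)$ is asymptotic to $2^{d-1}$ as $d$ grows. The proofs use fans, the
space of real places, and coverings of vector spaces over $\ff$ by cosets.
\end{abstract}

\section{Introduction}

Let $V\subset\rr^n$ be an algebraic set of dimension $d\ge1$. A subset of $V$
is called {\it basic open} if it is given by polynomial inequalities
$f_1>0,\ldots,f_s>0$. Every open semialgebraic subset of $V$ is a finite union
of such sets. L.~Br\"ocker discovered that both the number of inequalities and
the number of sets can be bounded in terms of $d$ alone (see \cite{Br91}).
The first number is known exactly: by the theorem of Br\"ocker and
C.~Scheiderer \cite{Sch89}, $d$ inequalities suffice, and this is optimal.
The best bound for the second number is denoted by $t(V)$. This paper is
concerned with the remaining question: How large is $t(V)$?

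The question has a birational version. Let $\tau(d)$ be the least number such
that every constructible set of orderings of a function field in $d$ variables
over $\rr$ is a union of $\tau(d)$ basic sets. Using the reduced theory of
quadratic forms, Br\"ocker proved that $\tau(1)\le1$, $\tau(2)\le2$, and
$$
\tau(d)\le\binom{4^{d-1}-2^{d-1}+1}{2\cdot4^{d-2}-2^{d-2}+1}
\quad\text{for }d\ge3.
$$
Together with the inequality $t(V)\le\tau(1)+\ldots+\tau(d)$ this gives
$t(V)\le1719$ in dimension $3$. These results are presented in the books of
C.~Andradas, L.~Br\"ocker and J.~Ruiz \cite{ABR96} and of M.~Marshall
\cite{Ma96}. To our knowledge, neither the value of $t(V)$ in dimension $3$
nor its asymptotic behaviour has been determined.

Our main results are Theorems~\ref{large} and~\ref{three}. They say that
$$
t(V)=2^{d-1}\Bigl(1+O\Bigl(\frac{\log d}{d}\Bigr)\Bigr)
$$
uniformly in $V$, and that $t(V)=6$ for every $V$ of dimension $3$.

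We do not use quadratic forms directly. On a model with normal crossings a
semialgebraic set is locally a subset of $\ff^d$, and Br\"ocker's fan criterion
turns the problem into that of covering these subsets by affine subspaces in a
coherent way. Such models were used to recognize basic sets by
F.~Acquistapace, F.~Broglia and M.~V\'elez \cite{ABV99}. Along a curve of the
model the directions of the subspaces cannot vary, and this gives the lower
bound (Section~\ref{lists}). The difficulty in attaining it lies at the points
where several curves meet. There we let the covering depend on the real place,
and not only on its centre.

\section{Orderings, places and fans}\label{ord}

In this section we recall some facts from \cite{La83} and \cite{ABR96} and
derive a method for producing coverings by basic sets.

Let $K$ be a formally real finitely generated extension of $\rr$ of
transcendence degree $d$. We regard its orderings as characters
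$K^\times\to\{\pm1\}$. They form a compact totally disconnected space $X$.
The {\it basic} sets are the sets $\{f_1>0,\ldots,f_s>0\}$ with
$f_i\in K^\times$, and the {\it constructible} sets are the open and closed
ones. Let $\Pl$ be the space of places $\xi\colon K\to\rr\cup\{\infty\}$ and
$\lambda\colon X\to\Pl$ the natural map. For a valuation $v$ of $K$ let $X_v$
be the set of orderings for which the valuation ring is convex.

By a {\it twist} we mean a pair $(v,\chi)$, where $X_v\ne\emptyset$ and $\chi$
is a homomorphism from the value group to $\{\pm1\}$. We also view $\chi$ as a
character of $K^\times$. We use the following facts.
\begin{enumerate}
\item[(O1)] The space $\Pl$ is compact Hausdorff. The map $\lambda$ and the
maps $\xi\mapsto\xi(f)$ are continuous. For disjoint closed subsets $F$, $F'$
of $\Pl$ some $g\in K^\times$ is positive on $\lambda^{-1}(F)$ and negative on
$\lambda^{-1}(F')$ (see \cite[\S9]{La83}).
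\item[(O2)] If $(v,\chi)$ is a twist and $\alpha\in X_v$, then
$\alpha\chi\in X_v$ and $\lambda(\alpha\chi)=\lambda(\alpha)$. Any two
orderings with the same place are related in this way (the Baer--Krull
theorem).
\item[(O3)] A {\it four-element fan}, i.e., a set of four orderings with
product $1$, has the form $\{\alpha,\alpha\chi,\beta,\beta\chi\}$ for some
twist $(v,\chi)$ and $\alpha,\beta\in X_v$ (Br\"ocker's trivialization
theorem, see \cite[\S5]{La83}).
\item[(O4)] A constructible set is basic if and only if it meets no
four-element fan in exactly three elements (Br\"ocker's criterion, see
\cite[Ch.~IV, \S7]{ABR96}).
\end{enumerate}

\begin{dfn}
A subset $A\subset X$ is {\it admissible} if

(a) $A$ is an open and closed subset of $\lambda^{-1}(U)$ for some open
$U\subset\Pl$;

(b) for every twist $(v,\chi)$ and all $\alpha,\beta\in X_v$, the conditions
$\alpha,\alpha\chi,\beta\in A$ imply $\beta\chi\in A$.
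\end{dfn}

\begin{lem}\label{shrink}
A constructible set $C$ which is a union of $N$ admissible sets is a union of
$N$ basic sets.
\end{lem}
\begin{proof}
Let $C=\bigcup A_i$, with open sets $U_i$ as in (a). Since $C$ is compact, it
is covered by compact sets $A_i'\subset A_i$. By (O1) there is $g_i$ with
$A_i'\subset\{g_i>0\}\subset\lambda^{-1}(U_i)$. The sets
$B_i=A_i\cap\{g_i>0\}$ are constructible and their union is $C$. Suppose that
three elements of a four-element fan lie in $B_i$. The fourth lies in $A_i$ by
(O3) and (b). It makes $g_i$ positive, being the product of the other three.
So $B_i$ is basic by (O4).
\end{proof}

Let $w$ be a real function on $X$. We say that a twist $(v,\chi)$
{\it preserves} $w$ if $w(\alpha\chi)=w(\alpha)$ for all $\alpha\in X_v$, and
that it {\it separates} $w$ if $w(\alpha\chi)w(\alpha)=0$ for all
$\alpha\in X_v$.

\begin{cor}\label{func}
Let $w_1,\ldots,w_N\colon X\to[0,1]$ be continuous functions whose maximum is
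the characteristic function of $C$. Assume that for every $i$ each twist
preserves or separates $w_i$. Then $C$ is a union of $N$ basic sets.
\end{cor}
\begin{proof}
The set $A_i=\{w_i>1/2\}$ satisfies (b). Let $U_i$ be the complement of the
compact set $\lambda(\{w_i=1/2\})$. By (O2), $w_i$ takes at most one non-zero
value on a fibre of $\lambda$. Hence
$A_i=\{w_i\ge1/2\}\cap\lambda^{-1}(U_i)$, and (a) holds.
\end{proof}

Next we describe a constructible set $C$ on a model. By Hironaka's theorem
there are a smooth projective model $Y$ of $K$ and a divisor $D$ with simple
normal crossings which supports the divisors of the functions defining $C$.
Blow up the strata of $D$ in order of increasing dimension, and label each
component of the total transform by the codimension of the stratum it comes
from. Components with the same label are disjoint. So we may assume that
$D=D_1+\ldots+D_d$, where each $D_j$ is smooth, possibly reducible or empty.

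The set $M=Y(\rr)$ is a compact $d$-manifold. Taking centres gives a continuous
map $c\colon\Pl\to M$, and we write $c(\alpha)$ for $c(\lambda(\alpha))$. We
write signs additively, as elements of $\ff$. Let $P\to M$ be the principal
$\ff^d$-bundle of orientations of the real line bundles
$\mathcal{O}(D_1),\ldots,\mathcal{O}(D_d)$. Local equations $x_1,\ldots,x_d$
of the $D_j$ on an open set $G\subset M$ identify $P|_G$ with $G\times\ff^d$,
and the formula
$$
\sigma(\alpha)=\bigl(c(\alpha);\text{ the signs of }x_1,\ldots,x_d
\text{ at }\alpha\bigr)
$$
defines a continuous map $\sigma\colon X\to P$. Locally the functions defining
$C$ are monomials in the $x_j$ times units. Therefore, for small $G$ there is a
{\it pattern} $T\subset\ff^d$ such that an ordering $\alpha$ centred in $G$
lies in $C$ if and only if $\sigma(\alpha)\in G\times T$.

Let $(v,\chi)$ be a twist and $y\in Y$ the centre of $v$. Then $c(\alpha)$ lies
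in the closure of $y$ for every $\alpha\in X_v$. The values of $\chi$ on local
equations of the $D_j$ at $y$ form a vector $u\in\ff^d$, which we call the
{\it vector} of the twist. We have
\begin{equation}\label{vec}
\sigma(\alpha\chi)=\sigma(\alpha)+u\ \text{ for }\alpha\in X_v,
\qquad u_j=0\ \text{ if }y\notin D_j.
\end{equation}

Finally we recall Br\"ocker's reduction to function fields, with a proof.

\begin{prop}\label{red}
If $\dim V=d\ge1$, then $t(V)\le\tau(1)+\ldots+\tau(d)$.
\end{prop}
\begin{proof}
In dimension at most $1$ every open semialgebraic set is basic \cite{Br91}.
Let $d\ge2$ and let $S\subset V$ be open and semialgebraic. On each
$d$-dimensional component $V_i$ of $V$, outside a proper algebraic subset, $S$
coincides with a set $\bigcup_{j\le\tau(d)}\bigcap_k\{f_{ijk}>0\}$. Let $W$ be
an algebraic set of dimension $d-1$ or less containing these subsets, the
intersections of the $V_i$, and the other components of $V$. Let $g_i$ be a
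polynomial with zero set $W\cup\bigcup_{i'\ne i}V_{i'}$. Then the polynomials
$\sum_ig_i^2f_{ijk}$ define $\tau(d)$ basic open sets with union
$S\setminus W$.

By induction it remains to enlarge a set $B=W\cap\{f_1>0,\ldots,f_s>0\}$
contained in $S$ to a basic open subset of $V$ contained in $S$. Let
$f=\prod f_k$, and let $h\ge0$ be a polynomial with zero set $W$. On the closed
set $\{f_1\ge0,\ldots,f_s\ge0\}\setminus S$ every zero of $h$ is a zero of $f$.
By the \L ojasiewicz inequality \cite[\S2.6]{BCR98} we have $f^N\le qh$ on this
set for some $N$ and some polynomial $q$. The inequalities $f_k>0$ and
$f^N>qh$ define the required set.
\end{proof}

\section{Universal lists of subspaces}\label{lists}

\begin{dfn}
A list $L_1,\ldots,L_N$ of linear subspaces of $\ff^m$, with repetitions
allowed, is {\it universal} if every subset of $\ff^m$ can be written as
$B_1\cup\ldots\cup B_N$, where each $B_i$ is empty or a coset of $L_i$.
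The least length of a universal list is denoted by $\rho(m)$.
\end{dfn}

\begin{ex}\label{square}
Two zero subspaces and one line $L$ form a universal list in $\ff^2$.
Indeed, a subset with more than two elements contains a coset of $L$.
\end{ex}

\begin{lem}\label{rho}
For all integers $m,b\ge1$,
$$
\rho(m)\ge2^{m-1}+1,\qquad
\rho(8b)\le2^{8b}\Bigl(\frac12+\frac{3}{2^b}\Bigr).
$$
\end{lem}
\begin{proof}
Let $L_1,\ldots,L_N$ be universal. For each linear hyperplane $H$ we have
$\sum_{L_i\subset H}|L_i|\ge2^{m-1}$. A subspace $L$ lies in $2^m/|L|-1$
hyperplanes, so summation over $H$ gives
$$
\sum_i(2^m-|L_i|)\ge2^{m-1}(2^m-1).
$$
Thus $N\ge2^{m-1}$. Equality would force all $L_i$ to be zero, and then $\ff^m$
itself could not be covered.

For the second inequality put $h=2^b$ and $q=h^2$. Fix a subspace
$E\subset\ff^{8b}$ with $q$ elements, and call its $q^3$ cosets rows. Let
$T\subset\ff^{8b}$. If a row contains at most $h$ points of $T$, leave them
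single. Otherwise leave at most one of them single, so that an even number
$n\ge h$ remains, and choose a uniformly random perfect matching of these.
Make the choices independently for different rows.

Fix $e\in E\setminus\{0\}$. In one row the number of matched pairs with
difference $e$ is at most $q/2$. Its mean is at most
$\frac{n/2}{n-1}\le\frac12+\frac1h\le1$, so its variance is at most $q/2$.
By Chebyshev's inequality the total over all rows exceeds its mean by more than
$q^3/h=q^{5/2}$ with probability at most $1/(2q)$. Hence for some choice of the
matchings every $e$ occurs at most $q^3(\frac12+\frac2h)$ times. That many
copies of each line of $E$, together with $hq^3=q^4/h$ zero subspaces,
therefore form a universal list.
\end{proof}

\begin{prop}\label{lower}
If $\dim V=d\ge1$, then
$$
t(V)\ge\rho(0)+\ldots+\rho(d-1)\ge2^{d-1}+d-1.
$$
\end{prop}
\begin{proof}
Near a suitable point, $V$ is an analytic manifold on which some affine linear
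functions $z,x_1,\ldots,x_{d-1}$ are coordinates centred at that point. We work
in a small coordinate box. For $0\le m<d$ and $T\subset\ff^m$ choose pairwise
disjoint open intervals $I_{m,T}$ on the $z$-axis. Let $S$ be the union of the
open sets
$$
\{z\in I_{m,T},\ \ x_1\cdots x_m\ne0,\ \
\text{the sign vector of }(x_1,\ldots,x_m)\text{ lies in }T\}.
$$
Write $S$ as a finite union of non-empty basic open sets. Put
$W_m=\{x_{m+1}=\ldots=x_{d-1}=0\}$. Define the level of one of these basic sets
as the least $m$ for which it meets $W_m$. We show that at least $\rho(m)$ of
them have level $m$.

Let $f$ be a defining polynomial which is not identically zero on $W_m$.
Take the lowest term of $f|_{W_m}$ in $x_m$, then the lowest term of its
coefficient in $x_{m-1}$, and so on. We obtain a term
$a_f(z)x_1^{n_1}\cdots x_m^{n_m}$. Given $T$, fix $z\in I_{m,T}$ at which no
$a_f$ vanishes. Choose $|x_1|>0$ small enough, then $|x_2|>0$ small enough,
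and so on. This gives $2^m$ test points in $W_m$, indexed by $\ff^m$, at which
each $f$ has the sign of its lowest term. Those lying in $S$ are indexed by
$T$.

A set of level $m'<m$ contains no test point. Indeed, the lowest terms of its
polynomials involve only $x_1,\ldots,x_{m'}$. So with a test point it would
contain the projection of that point to $W_{m'}$, which is not in $S$. Sets of
level greater than $m$ miss $W_m$. For a set $B$ of level $m$, the test points
in $B$ are the solutions of a system of linear equations over $\ff$. The
homogeneous part of the system is given by the exponents $n_i$, so it does not
depend on $T$. The kernels of these systems form a universal list.

The last inequality follows from $\rho(0)=1$ and Lemma~\ref{rho}.
\end{proof}

\section{Algebraic sets of large dimension}

We need a general position lemma for finite coverings. It is similar in spirit
to P.~Ostrand's description of dimension \cite{Os65}.

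\begin{lem}\label{sect}
Let $Q\to M$ be an $n$-sheeted covering of a compact smooth $d$-manifold, and
let $\mathcal{U}$ be an open cover of $M$. There are open sets
$Q_1,\ldots,Q_n\subset Q$ such that
\begin{enumerate}
\item each $Q_i$ maps injectively onto an open set $M_i\subset M$;
\item each connected component of $M_i$ lies in a member of $\mathcal{U}$;
\item the set $Z=Q\setminus\bigcup Q_i$ has at most $2d$ points in each fibre.
\end{enumerate}
\end{lem}
\begin{proof}
Embed $M$ in $\rr^N$ on so large a scale that its intersection with any cube of
side $3$ lies in a member of $\mathcal{U}$. Pull the coordinates back to
functions $F_1,\ldots,F_N$ on $Q$, and put $F_0=0$. Choose a finite-dimensional
space of smooth functions on $Q$ which realizes arbitrary values on each fibre,
e.g., the polynomials of degree at most $n$ for an embedding of $Q$. Perturb
$F_0,\ldots,F_N$ by elements of this space of absolute value less than $1$.

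Over a trivializing chart consider the equations $F_0(q)=F_0(q')$ and
$F_a(q)=l$. Here $q\ne q'$ are sheets, $a\ge1$, and $l\in\mathbb{Z}$. Any
$d+1$ of them with independent linear parts define a submanifold of codimension
$d+1$ in the product of the chart and the space of perturbations. Its
projection to the latter has measure zero. So we can choose the perturbation in
such a way that the equations satisfied at any point of $M$ have rank at most
$d$. They then involve at most $2d$ points of the fibre.

Let $Z$ be the closed set of all points involved in a satisfied equation.
Let $Q_i$ consist of those $q\notin Z$ for which exactly $i-1$ points of the
same fibre have a smaller value of $F_0$. Then 1 and 3 hold. On a component of
$Q_i$ the functions $F_1,\ldots,F_N$ take no integer values, which gives 2.
\end{proof}

\begin{thm}\label{large}
We have $\tau(d)=2^{d-2}\bigl(1+O(\frac{\log d}{d})\bigr)$. For every real
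algebraic set $V$ of dimension $d\ge2$,
$$
2^{d-1}+d-1\le t(V)\le2^{d-1}\Bigl(1+O\Bigl(\frac{\log d}{d}\Bigr)\Bigr).
$$
The implied constants are absolute.
\end{thm}
\begin{proof}
By Propositions~\ref{red} and~\ref{lower} it suffices to prove the upper
estimate for $\tau(d)$ when $d$ is large. Let $C\subset X$ be constructible.
We keep the notation of Section~\ref{ord} and cover $C$ by three families of
admissible sets, of which only the first contributes to the main term.

Put $k=8\lceil\log_2d\rceil$ and $r=\lfloor d/(2k)\rfloor\ge1$. Choose disjoint
subsets $J_1,\ldots,J_r$ of $\{1,\ldots,d\}$ with $k$ elements each. Let
$E_s\subset\ff^d$ be the coordinate subspace corresponding to $J_s$. Set
$$
\one=(1,\ldots,1),\qquad W=E_1\oplus\ldots\oplus E_r\oplus\langle\one\rangle.
$$
The covering $Q=P/W$ has $n=2^{d-rk-1}$ sheets. Apply Lemma~\ref{sect} to it,
with a cover by sets over which $C$ has a pattern. For each $i$ and each
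component $G$ of $M_i$ fix a trivialization $P|_G=G\times\ff^d$ and a pattern
$T_G$. Over $G$ the set $Q_i$ corresponds to a coset $W_G$ of $W$. Divide the
indices $1,\ldots,n$ into $\lceil n/r\rceil$ groups of size at most $r$. Give
the members of each group distinct labels $s(i)\in\{1,\ldots,r\}$.

For each $j$ choose a sum of squares $\varphi_j\in K$ which near every point of
$M$ is a unit times the square of a local equation of $D_j$. One can take
$\sum t_a^2/\sum z_b^2$, where the $z_b$ generate a sufficiently ample line
bundle $\mathcal{L}$ and the $t_a$ generate $\mathcal{L}(-D_j)$. Scale these
functions so that $\sum\varphi_j<1$ on $M$. Put
$$
a_s=\sum_{j\notin J_s}\varphi_j,\qquad b_s=\sum_{j\in J_s}\varphi_j,
$$
$$
\Sigma_s=\{\xi\in\Pl\mid\xi(a_s/b_s^2)=0\},\qquad
\Omega_s=\{\xi\in\Pl\mid\xi(a_s/b_s^2)<1\}.
$$
The closed set $\Sigma_s$ lies in the open set $\Omega_s$. If $s\ne s'$, then
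$b_{s'}\le a_s<b_s^2<b_s$ at any ordering over $\Omega_s$. So the $\Omega_s$
are pairwise disjoint.

\medskip
{\it The first family.} Fix $i$, put $s=s(i)$, and choose a universal list
$(L_\mu)$ of length $\rho(k)$ in $E_s$. For each component $G$ of $M_i$ number
the $2^{(r-1)k}$ cosets of $E_s\oplus\langle\one\rangle$ in $W_G$. The $\nu$-th
of them consists of two cosets of $E_s$. Decompose the part of $T_G$ in each of
these two by means of the list. Let $B_{G\nu\mu}$ be the union of the at most
two cosets of $L_\mu$ which occur. It is empty or an affine subspace. Set
$$
A_{i\nu\mu}=\Bigl\{\alpha\ \Bigm|\ \lambda(\alpha)\notin\Sigma_s,\ \
\sigma(\alpha)\in\bigcup_GG\times B_{G\nu\mu}\Bigr\}.
$$

This set satisfies (a) with $U=c^{-1}(M_i)\setminus\Sigma_s$. To check (b),
take a twist $(v,\chi)$ with centre $y$ and vector $u$. Suppose that
$\alpha,\alpha\chi,\beta\in A_{i\nu\mu}\cap X_v$. By (\ref{vec}),
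$u\in E_s\oplus\langle\one\rangle$. If $u\in E_s$, then $u\in L_\mu$. All the
sets $B_{G\nu\mu}$ are invariant under $L_\mu$, so
$\beta\chi\in A_{i\nu\mu}$.

If $u\notin E_s$, then $y\in D_j$ for all $j\notin J_s$, so $v(a_s)>0$. Since
$\lambda(\alpha)\notin\Sigma_s$, also $v(b_s)>0$. Hence $y$ lies on all the
$D_j$ and is a closed point. Then $c(\alpha)=c(\beta)=y$, and
$\sigma(\alpha),\sigma(\alpha\chi),\sigma(\beta)$ belong to one affine
subspace $B_{G\nu\mu}$. So does their sum $\sigma(\beta\chi)$.

By Lemma~\ref{rho} the number of sets in this family is
$$
n\,2^{(r-1)k}\rho(k)=2^{d-k-1}\rho(k)\le2^{d-2}(1+6/d).
$$

\medskip
{\it The second family.} For each $i$ and $G$ number the $2^{rk}$ cosets of
$\langle\one\rangle$ in $W_G$. Let $B_{G\nu}$ be the part of $T_G$ in the
$\nu$-th of them. For each group of indices and each $\nu$ form the set
$$
A=\bigcup_i\Bigl\{\alpha\ \Bigm|\ \lambda(\alpha)\in\Omega_{s(i)},\ \
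\sigma(\alpha)\in\bigcup_GG\times B_{G\nu}\Bigr\}.
$$
Here $i$ runs through the group and $G$ through the components of $M_i$.
Condition (a) holds because the $\Omega_s$ are disjoint.

Let $\alpha,\alpha\chi,\beta\in A\cap X_v$. Then $u=0$ or $u=\one$, and in the
first case $\beta\chi\in A$. In the second case $y$ is a closed point on all
the $D_j$, and $v(b_s)>0$ for all $s$. Suppose that
$\lambda(\alpha)\in\Omega_s$ and $\lambda(\beta)\in\Omega_{s'}$ with
$s\ne s'$. Then $v(b_{s'})\ge v(a_s)\ge2v(b_s)$, and by symmetry
$v(b_s)\ge2v(b_{s'})$. This is impossible. So the same set $B_{G\nu}$ is used
for $\alpha$ and for $\beta$. It is a whole coset of $\langle\one\rangle$,
whence $\beta\chi\in A$.

This family has $\lceil n/r\rceil2^{rk}\le2^{d-1}/r+2^{d/2}$ members. The two
families together cover every $\alpha\in C$ for which the image of
$\sigma(\alpha)$ in $Q$ is not in $Z$.

\medskip
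{\it The third family.} The preimage of $Z$ in $P$ is closed and has at most
$2d|W|$ points in each fibre. So over a small neighbourhood of any point of $M$
it lies in at most $2d|W|$ sheets. Refine these neighbourhoods to an open cover
consisting of $d+1$ collections of pairwise disjoint sets. Over each of these
sets number those of the above sheets which belong to the pattern of $C$. For
each collection and each $\nu$ take the preimage under $\sigma$ of the union of
the $\nu$-th sheets. It is admissible, since it can contain both $\alpha$ and
$\alpha\chi$ only if $u=0$. These sets cover the rest of $C$, and there are at
most $4d(d+1)2^{d/2}$ of them.

All the sets constructed lie in $C$. By Lemma~\ref{shrink},
$$
\tau(d)\le2^{d-2}\Bigl(1+\frac6d+\frac2r\Bigr)+(2d+1)^2\,2^{d/2}.
$$
Since $1/r=O(\frac{\log d}{d})$, the theorem follows.
\end{proof}

\section{Algebraic sets of dimension $3$}

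In dimension $3$ there is no room for auxiliary families. We shall instead
deform one covering into another, and we begin with the combinatorics of these
deformations.

We view $\ff^3$ as the set of vertices of a cube. Fix $j\in\{1,2,3\}$. The two
faces on which the $j$-th coordinate is constant are called the {\it squares}.
A {\it block} is an affine subspace, possibly empty, which contains no edge of
either square. Thus a block is a set with at most one point in each square, or
a diagonal of a square, or a union of two diagonals, one from each square.

\begin{dfn}
A {\it $j$-cover} of $T\subset\ff^3$ is a triple $(B_1,B_2,B_3)$ of blocks with
union $T$. It is {\it adapted} if $B_j$ is a union of diagonals, possibly
empty, and the other two blocks have at most one point in each square. Two
$j$-covers of $T$ are {\it linked} if they are joined by a path of $j$-covers
of $T$, each step of which enlarges or shrinks one block.
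\end{dfn}

By Example~\ref{square}, applied to each square, every $T$ has an adapted
$j$-cover. We call $T$ {\it $j$-exceptional} if it consists of one square and
an edge of the other.

\begin{lem}\label{link}
If $T$ is not $j$-exceptional, then any two $j$-covers of $T$ are linked.
\end{lem}
\begin{proof}
Call the non-empty intersections of $T$ with the four diagonals {\it pieces},
and the pieces with two elements {\it pairs}. First we link any cover to one in
which every piece lies in a block.

Suppose that both squares contain a pair, and let $\Pi$ be the union of a pair
from each. If no block has four points, then some block consists of two points
of $\Pi$, and we enlarge it to $\Pi$. So assume that one block has four points.
Its complement $R$ in $T$ has at most one piece in each square. Suppose that a
pair $\{a,b\}\subset R$ is split between the other two blocks. Then these
blocks have at most one point in each square. If $R$ contains a second pair,
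they both lie in $R$, and we enlarge one of them to $R$. If not, we shrink them
to a partition of $R$. One of them is then $\{a\}$ or $\{b\}$, and we enlarge
it to $\{a,b\}$.

Suppose now that one square contains no pair. Then $|T|\le5$, and the blocks
have at most two points. Shrink them to a partition, and let $\{a,b\}$ be a
split pair. If some block is $\emptyset$, $\{a\}$ or $\{b\}$, we move $a$ and
$b$ into it. Otherwise the blocks are $\{a,p\}$, $\{b,q\}$, $\{e\}$, where $e$
lies in the square of $a$, and $p,q$ lie in the other. Moving $p$ to the block
of $e$ brings us to the previous situation. These moves split no pair, so we
can repeat them for a second pair if there is one.

After shrinking, our cover is a proper $3$-colouring of the following graph.
Its vertices are the pieces, and two pieces are adjacent if they lie in the
same square or have different sizes. Proper colourings which differ at one
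vertex are linked.

If the graph has no triangle, its components are complete bipartite graphs.
In each component one side is monochromatic, and we can make the other side
monochromatic too. The spare colour then lets us give the two sides any two
distinct colours.

If there is a triangle, it consists of two pieces $\pi_1,\pi_2$ of equal size
in one square and a piece $\pi$ of the other size in the other square. Since
$T$ is not exceptional, a fourth piece can be adjacent only to $\pi$. It
suffices to exchange the colours of $\pi$ and $\pi_i$ for $i=1,2$. Give the
fourth piece, if any, the colour of $\pi_{3-i}$. One of $\pi,\pi_i$ is a pair
$\{a,b\}$, and the other is a point $p$. Moving one point at a time, we change
the two blocks as follows:
$$
(\{a,b\},\{p\}),\quad(\{b\},\{a,p\}),\quad(\{b,p\},\{a\}),\quad
(\{p\},\{a,b\}).
$$
This is the required exchange.
\end{proof}

\begin{lem}\label{centre}
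For every $T\subset\ff^3$ there is a triple $\Cv_0$ which, for each $j=1,2,3$,
is a $j$-cover of $T$ linked to an adapted $j$-cover.
\end{lem}
\begin{proof}
Suppose that the complement of $T$ is an edge. By symmetry we may take it to be
$\{011,111\}$. Then
$$
\Cv_0=(\{010,101\},\{100,001\},\{000,110\})
$$
is itself adapted for $j=2,3$, and Lemma~\ref{link} applies for $j=1$.

In all other cases $T$ is not exceptional for any $j$. So it suffices to write
$T$ as a union of three affine subspaces containing no edge of the cube.
Divide $T$ according to the parity of the sum of the coordinates. Each part is
such a subspace, unless it has three elements, in which case it is a union of
two. If both parts have three elements, the complement of $T$ is an antipodal
pair, and we take the other three antipodal pairs.
\end{proof}

\begin{thm}\label{three}
We have $\tau(3)=3$, and $t(V)=6$ for every real algebraic set $V$ of
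dimension $3$.
\end{thm}
\begin{proof}
By Propositions~\ref{red} and~\ref{lower} and Br\"ocker's bounds
$\tau(1)\le1$, $\tau(2)\le2$, we have $6\le t(V)\le3+\tau(3)$. It remains to
construct, for a constructible set $C$, a map $w=(w_1,w_2,w_3)$ as in
Corollary~\ref{func}. It has to vanish outside $C$ and to map $C$ to
$$
\Delta=\{(t_1,t_2,t_3)\in[0,1]^3\mid\max t_i=1\},
$$
which is a topological disc.

The plan is as follows. Along the double curves of $D$ we use adapted covers.
At finitely many points of these curves we join them by the paths from
Lemmas~\ref{link} and~\ref{centre}. Each step of a path is made at places which
cannot see the directions being changed. We then extend $w$ over the surfaces.
There we meet a winding number, which is absorbed at finitely many further
points. At the end we check all twists.

Let $\widehat M=\sigma(X)\subset P$. In a trivialization it consists of the
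points over $p\in M$ whose $j$-th coordinate is the sign of $x_j(p)$ whenever
$x_j(p)\ne0$. Thus $\widehat M$ is the manifold with corners obtained by
cutting $M$ along $D$. The set $\widehat C=\sigma(C)$ is open and closed in
$\widehat M$, and $C=\sigma^{-1}(\widehat C)$.

\medskip
{\it The curves.} Let $\Gamma_j=M\cap\bigcap_{i\ne j}D_i$ and
$\Gamma=\bigcup\Gamma_j$. The fibre of $\widehat M$ over a point of $\Gamma_j$
which is not a triple point is a square. At each triple point apply
Lemma~\ref{centre} to the pattern of $C$. For each of the three axes we obtain
a path from $\Cv_0$ to an adapted cover. Its restrictions to the two squares
give adapted covers of the fibres of $\widehat C$ along the two half-axes.

Choose an auxiliary point on each component of the complement of the triple
points in $\Gamma$. Call the triple and auxiliary points {\it marked}. They cut
$\Gamma$ into open arcs, each having at most one end at a triple point.
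Transport the cover at that end along the arc. If there is no such end, take
any adapted cover, constant along the arc.

Consider an auxiliary point, say on $\Gamma_3$. Complete the equations
$x_1,x_2$ of $D_1,D_2$ to a regular system of parameters $x_1,x_2,x_3$. In
terms of their signs, $C$ is given by a set $T_0\times\ff$, which is not
$3$-exceptional. The covers on the two adjacent arcs form an adapted $3$-cover
of it. Let $\Cv_0$ be the $3$-cover which uses the first of the two in both
squares; it does not depend on the sign of $x_3$. By Lemma~\ref{link} there is
a path from $\Cv_0$ to the given cover. So at every marked point we have a
cover $\Cv_0$ and a path for each axis lying in $\Gamma$.

\medskip
{\it The marked points.} Let $p$ be a marked point with parameters
$x_1,x_2,x_3$. Let $N_p$ be a small closed coordinate ball around $p$, of
radius less than $1/2$. For $\alpha$ centred in $N_p$ let
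$\varepsilon(\alpha)\in\ff^3$ be the sign vector of the parameters.

Consider the path $\Cv_0,\ldots,\Cv_n$ for the axis $x_1=x_2=0$; the other axes
are treated symmetrically. The $l$-th step passes between two blocks
$B\subset B'$. Inserting steps, we may assume that $B$ is empty or of
codimension $1$ in $B'$. In the first case put $R_l=\emptyset$. In the second
put $R_l=L'\setminus L$, where $L\subset L'$ are the linear parts of $B$ and
$B'$.

\begin{clm}\label{walls}
There are integers $3\le a_1<\ldots<a_n$ and $3\le b_1<\ldots<b_n$ such that
the functions
$$
\psi_l=\bigl(x_1^2/x_3^{a_l}\bigr)^2+\bigl(x_2^2/x_3^{b_l}\bigr)^2
$$
have the following property. If $(v,\chi)$ is a twist with $v(\psi_l)=0$, then
the vector $e\in\ff^3$ of values of $\chi$ on $x_1,x_2,x_3$ is not in $R_l$.
\end{clm}
Indeed, $v(\psi_l)=0$ implies $2v(x_1)=a_lv(x_3)$ or $2v(x_2)=b_lv(x_3)$.
If all vectors of $R_l$ have third coordinate $1$, take $a_l$ and $b_l$ odd.
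Then $e_3=0$. Otherwise, since $L'$ contains neither $100$ nor $010$, we have
$R_l\subset\{110,z\}$ for some $z$ with $z_3=1$. Take $a_l$ and $b_l$ even,
with $a_l/2\equiv z_1+1$ and $b_l/2\equiv z_2+1$ modulo $2$. Then
$e_1=(z_1+1)e_3$ or $e_2=(z_2+1)e_3$, which excludes both $110$ and $z$.
We have imposed only congruences, so the sequences can be chosen increasing.

\medskip

Fix a continuous function $\kappa\colon[0,\infty]\to[0,1]$ equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty]$. For $\alpha$ centred in $N_p$, with place
$\xi$, define its {\it time} for this axis as $\sum_l\kappa(\xi(\psi_l))$. At
$\alpha$ we have $\psi_{l+1}\ge4\psi_l$. So if a summand is positive, all the
earlier ones equal $1$. Moreover, positive time implies $|x_1|,|x_2|<|x_3|$ at
$\alpha$. Hence at most one axis has positive time.

Let $\delta_l(\alpha)\in\{0,1\}^3$ record which blocks of $\Cv_l$ contain
$\varepsilon(\alpha)$. Interpolate linearly between consecutive values of $l$,
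and define $w(\alpha)$ to be the value at the time of $\alpha$. Here we use the
axis with positive time; if there is none, $w(\alpha)=\delta_0(\alpha)$.
The map $w$ is continuous. It vanishes outside $C$ and takes values in $\Delta$
on $C$, since consecutive vectors $\delta_l(\alpha)$ differ in at most one
entry.

Over $N_p\setminus\{p\}$ the times are continuous functions of the centre. At
an auxiliary point the time vanishes near $x_3=0$, where the sign of $x_3$ is
therefore irrelevant. So over $N_p\setminus\{p\}$ the map $w$ comes from a
continuous map on $\widehat M$. Over $\Gamma$ its components are the
characteristic functions of the blocks of the adapted covers. We use these
functions to define $w$ along the rest of the arcs.

Let $e_j$ now denote the $j$-th basis vector of $\ff^3$. Over the points of
$D_j$ other than the marked ones, wherever $w$ has been defined,
\begin{equation}\label{sep}
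w_i(q)\,w_i(q+e_j)=0\qquad(q\in\widehat M,\ i=1,2,3).
\end{equation}
Indeed, on $D_j$ the $j$-th axis has time zero, and the blocks for the other
axes contain no edge of direction $e_j$.

\medskip
{\it The surfaces.} Take the preimage of $D_j$ in $\widehat M$, remove the part
over the interiors of the balls $N_p$, and divide by the free involution
$q\mapsto q+e_j$. We obtain a compact surface, over whose boundary $w$ is
already given. We extend $w$ over each component $F$, keeping (\ref{sep}).

The points of $F$ have $0$, $1$ or $2$ preimages in $\widehat C$. In the first
case $w=0$. In the second we have to extend a map to the disc $\Delta$, which
is possible by Tietze's theorem. In the third we have to extend a section of a
bundle with fibre
$$
\Theta=\{(t,t')\in\Delta^2\mid t_it_i'=0\text{ for }i=1,2,3\}.
$$
This space is a hexagon, whose vertices are the ordered pairs of distinct basis
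vectors. Exchanging $t$ and $t'$ rotates it by a half-turn. Let
$H=\{x\in S^2\mid x_1\ge0\}$. We can therefore choose a continuous map
$\Phi\colon H\to\Delta$ for which
\begin{equation}\label{wind}
\partial H\to\Theta,\qquad x\mapsto(\Phi(x),\Phi(-x))
\end{equation}
is a homeomorphism.

A section of a circle bundle over $\partial F$ extends over the $1$-skeleton of
a triangulation of $F$. Hence it extends over $F$ with finitely many interior
singularities, which we may split into singularities of degree $\pm1$. At such
a point $p$ choose parameters $x_1,x_2,x_3$, with $x_1$ an equation of $D_j$.
Changing the sign of $x_3$ if necessary, and applying a homotopy in a punctured
disc, we may assume that near $p$ the section is the radial extension of
(\ref{wind}).

For $\alpha$ centred in a small closed ball $N_p$ about this point, put
$w(\alpha)=\Phi(\theta(\alpha))$. Here $\theta(\alpha)\in H$ is the real vector
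infinitely close at $\alpha$ to $\mathrm{sgn}(x_1)\,x/|x|$, where
$x=(x_1,x_2,x_3)$. This is continuous. Over $N_p\setminus\{p\}$ it comes from a
map on $\widehat M$ which agrees with our section.

We call the marked points and these singularities {\it special}. Over the
complement of the special points, $w$ is now given on a closed subset of
$\widehat C$, namely over $D$ and over the balls. Extend it to the rest of
$\widehat C$ by Tietze's theorem, with values in $\Delta$, and by zero outside
$\widehat C$. Composing with $\sigma$, and using the above formulas in the
balls, we get a continuous map $w\colon X\to[0,1]^3$. The maximum of its
components is the characteristic function of $C$.

\begin{clm}
Every twist $(v,\chi)$ preserves or separates each $w_i$.
\end{clm}
Let $y$ be the centre of $v$. There are three cases.

1. {\it The point $y$ is marked.} All $\alpha\in X_v$ are centred at $y$, and
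$\varepsilon(\alpha\chi)=\varepsilon(\alpha)+e$ with $e$ independent of
$\alpha$. If none of the functions $\psi_l$ has value $0$ under $v$, the times
are constant integers on $X_v$. Then $w_i$ is the characteristic function of an
affine subspace, composed with $\varepsilon$, and the claim is clear.

Let $v(\psi_l)=0$, say for the third axis. The values $v(\psi_1),\ldots,
v(\psi_n)$ strictly decrease, so the time lies in $[l-1,l]$ on $X_v$. The other
axes have time zero, as $v(x_1),v(x_2)>v(x_3)$. Only the block changed in the
$l$-th step needs attention. If $B=\emptyset$, then $w_i$ is a function of the
place times the characteristic function of $B'$, and the claim is again clear.
Otherwise $e\notin L'\setminus L$ by Claim~\ref{walls}. The twist preserves
$w_i$ if $e\in L$, and separates it if $e\notin L'$.

2. {\it The point $y$ is a singularity of a section.} Let $\gamma$ be the least
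of $v(x_1),v(x_2),v(x_3)$, and put $\eta=\chi(v(x_1)-\gamma)$. Dividing $x$ by a
coordinate of largest absolute value at $\alpha$, we see that
\begin{equation}\label{flip}
\theta(\alpha\chi)=\eta\,\theta(\alpha)\qquad\text{for }\alpha\in X_v.
\end{equation}
If $\eta=1$, the twist preserves $w_i$. If $\eta=-1$, all the points
$\theta(\alpha)$ lie on $\partial H$, and the twist separates $w_i$ by
(\ref{wind}).

3. {\it The point $y$ is not special.} Then the vector $u$ of the twist has at
most two non-zero coordinates. We show that the twist preserves $w_i$ if $u=0$
or $u=\one+e_i$, and separates it otherwise. This can be checked for one
$\alpha\in X_v$ at a time. Let $p=c(\alpha)$. If $p$ is not special, the
assertion follows from (\ref{vec}), (\ref{sep}) and the definition of an
adapted cover.

If $p$ is special, then $y\ne p$, so one of the parameters at $p$ is a unit for
$v$. For a singularity of a section, formula (\ref{flip}) holds at $\alpha$
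with $\gamma=0$. Thus $\eta=-1$ exactly when $u\ne0$, as required.

Finally, let $p$ be marked. If $y$ lies on two of the $D_j$, then all the
$\psi_l$ for that axis vanish at $\lambda(\alpha)$, and $w$ is given by the
adapted cover. Otherwise $u=0$, or $u=e_j$ and $y\in D_j$. In the latter case
the $j$-th axis has time zero, so the blocks in use contain no edge of
direction $e_j$. This settles the matter when
$\varepsilon(\alpha\chi)=\varepsilon(\alpha)+u$. That equality can fail only at
an auxiliary point with $v(x_3)>0$, and only in the third coordinate. But then
the time is zero, and $\Cv_0$ does not depend on that coordinate.

\medskip

The claim is proved. By Corollary~\ref{func}, $C$ is a union of three basic
sets.
\end{proof}

Combining this with the theorem of Br\"ocker and Scheiderer we obtain:

\begin{cor}
Every open semialgebraic subset of $\rr^3$ has the form
$$
\bigcup_{i=1}^6\{f_i>0,\ g_i>0,\ h_i>0\}
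$$
with polynomials $f_i,g_i,h_i$. Five sets do not suffice in general, however
many inequalities are allowed in each.
\end{cor}

\begin{rem}
The lower bound $2^{d-1}+d-1$ is thus the exact value of $t(V)$ for $d\le3$,
and it is asymptotically exact. We do not know whether it is exact for any
$d\ge4$. Our upper bounds use the compactness of $Y(\rr)$, and we make no claim
for other real closed fields.
\end{rem}

\end{document}
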